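# Cutwidth and linear arrangement of multigraphs are as hard as satisfiability

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an $n$-vertex multigraph, dynamic programming over vertex subsets computes the cutwidth and a minimum linear arrangement in time $O^*(2^n)$. We prove that an $O^*(c^n)$-time algorithm for either problem would solve $k$-SAT in time $O((c+\varepsilon)^n)$ for every $k$ and every $\varepsilon>0$. Thus the base $2$ is optimal for both problems unless the Strong Exponential Time Hypothesis fails. The reductions are deterministic and produce multigraphs with $n+o(n)$ vertices and polynomially many edges.

Under the same hypothesis, we deduce that the base $2$ is optimal for cutwidth of simple graphs parameterized by the size of a vertex cover, matching the algorithm of Cygan, Lokshtanov, Pilipczuk, Pilipczuk, and Saurabh [Algorithmica (2014)]. It is also optimal for join ordering, matching the algorithm of Selinger et al. [SIGMOD (1979)] for left-deep plans.

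## 1 Introduction

A *layout* of a multigraph $G$ is an ordering $v_1,\dots,v_n$ of its vertices. For $S\subseteq V(G)$, let $\delta_G(S)$ be the number of edges with exactly one end in $S$. The *width* and the *length* of the layout are
$$\max_{i}\ \delta_G(\{v_1,\dots,v_i\})\qquad\text{and}\qquad \sum_{i}\delta_G(\{v_1,\dots,v_i\})=\sum_{v_iv_j\in E(G)}|i-j|.$$
The *cutwidth* of $G$ is the least width of a layout, and a *minimum linear arrangement* is a layout of least length. Multigraphs are given by their lists of edges, so they are the same as graphs with edge weights written in unary. The $O^*(\cdot)$-notation omits factors polynomial in the input size.

Both problems are NP-hard, and Bonnet [6] recently proved that they are NP-hard to approximate within any constant factor. Both can be solved in time $O^*(2^n)$ by the dynamic programming of Bellman [2] and Held and Karp [11]. Bodlaender, Fomin, Koster, Kratsch, and Thilikos [5] described a large class of vertex ordering problems to which this method applies.

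Several related problems have exponentially faster algorithms.

- Tree-width can be computed in time $O(1.7347^n)$ [9].
- Path-width can be computed in time $O(1.89^n)$ [14].
- A maximum cut or a minimum bisection of a multigraph can be found in time $O^*(2^{\omega n/3})$, where $\omega$ is the matrix multiplication exponent [19].

Whether the base $2$ can be lowered for cutwidth or minimum linear arrangement has remained open, with or without weights; see [4, 5, 8]. Cygan et al. [8] lowered it for cutwidth of bipartite graphs. Bentert, Fomin, Inamdar, and Saurabh [4] lowered it for approximate versions of both problems.

### 1.1 Lower bounds for multigraphs

We show that for multigraphs, any improvement of the base carries over to satisfiability.

**Theorem 1.1.** *Let $c>1$. If the cutwidth of an $n$-vertex multigraph can be computed in time $O^*(c^n)$, then for all $k$ and $\varepsilon>0$, $k$-SAT on $n$ variables can be solved in time $O((c+\varepsilon)^n)$.*

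**Theorem 1.2.** *Let $c>1$. If the least length of a layout of an $n$-vertex multigraph can be computed in time $O^*(c^n)$, then for all $k$ and $\varepsilon>0$, $k$-SAT on $n$ variables can be solved in time $O((c+\varepsilon)^n)$.*

The *Strong Exponential Time Hypothesis* (SETH) of Impagliazzo and Paturi [12] asserts that there is no $c<2$ such that $k$-SAT can be solved in time $O(c^n)$ for every $k$. Under SETH, the optimal base is therefore exactly $2$ for both problems.

Our constructions use polynomially many parallel edges. They do not settle the question for simple graphs measured by the number of vertices, which remains open.

Lower bounds with base $2$ under SETH are known for problems on set systems, such as Hitting Set and Set Splitting [7]. For graph problems measured by the number of vertices, such bounds have been hard to obtain. Belova, Golovnev, Kulikov, Mihajlin, and Sharipov [3] showed that a deterministic reduction of this kind to Hamiltonian Path, Independent Set, or Chromatic Number would imply new circuit lower bounds. To our knowledge, no such lower bound was known for either of our two problems.

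### 1.2 Applications to simple graphs and join ordering

Cygan et al. [8] computed the cutwidth of a simple graph with a vertex cover of size $p$ in time $O^*(2^p)$. We show that this base is optimal.

**Corollary 1.3.** *Unless SETH fails, there is no $c<2$ such that the cutwidth of a simple bipartite graph, given with a vertex cover of size $p$, can be computed in time $O^*(c^p)$.*

In the *join ordering* problem, we are given $n$ relations. Each relation $u$ has a positive integer *cardinality* $N_u$, and each pair has a rational *selectivity* $\sigma_{uv}\in(0,1]$. These numbers are written in binary. The *size* of a set $S$ of relations is
$$\prod_{u\in S}N_u\prod_{\{u,v\}\subseteq S}\sigma_{uv}.$$
A *plan* is a rooted binary tree whose leaves are the relations. It is *left-deep* if every internal node has a leaf child. The size of an internal node is the size of the set of leaves below it. The costs $C_{\rm out}$ and $C_{\max}$ of a plan are the sum and the maximum of these sizes.

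Selinger et al. [17] find an optimal left-deep plan in time $O^*(2^n)$. Stoian and Kipf [18] obtain the same bound for arbitrary plans under $C_{\max}$.

**Corollary 1.4.** *Unless SETH fails, there is no $c<2$ such that an optimal plan for $n$ relations can be found in time $O^*(c^n)$. This holds for both $C_{\rm out}$ and $C_{\max}$, and for both left-deep and arbitrary plans.*

### 1.3 Main idea

Each variable becomes one vertex, called a *cell*. The variable is true if its cell appears before a gadget of $o(n)$ further vertices. The size of a cut is only a quadratic function of the assignment, and by [19] one such function is too easy to optimize. We therefore use the order inside the gadget, where the position of one vertex can carry many bits. A single vertex, called a *reader*, sees many variables as one binary number and checks many clauses at once.

For cutwidth, a reader with value $h$ is compared with a decreasing threshold $\theta$. When placed optimally, it lowers the cut by a multiple of $\max(h-\theta,0)$. We choose the thresholds so that the sum of these terms is a quadratic polynomial in $h$, minus $1$ if $h$ is forbidden. Edges between cells cancel the quadratic polynomial. A second construction prevents the assignment from changing while the thresholds decrease.

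For linear arrangement, we force the position of each reader to be an affine function of its value. The quadratic terms needed for this can only be approximated by distances. The position of the reader, however, contains enough information to cancel the error exactly.

Several ingredients are standard. Quadratic submodular functions are represented by cuts as in Picard and Ratliff [16]. Auxiliary vertices represent truncated linear terms as in Kohli, Ladický, and Torr [15]. Packing many variables into one number is common in lower bounds under SETH; see, for example, [1].

### 1.4 Overview

Section 2 fixes the form of our reductions. Section 3 reduces an ordering problem for quadratic submodular functions to cutwidth. Section 4 encodes satisfiability in that problem and proves Theorem 1.1. Section 5 derives the two corollaries. Section 6, which depends only on Section 2, proves Theorem 1.2.

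## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and $y_+=\max(y,0)$. Logarithms have base $2$. The *second difference* of a function $\eta$ at an integer $i$ is $\eta(i-1)-2\eta(i)+\eta(i+1)$. The *prefixes* of an ordering are its initial segments, including the empty set and the whole set.

### 2.1 Tight reductions

We use the sparsification lemma.

**Theorem 2.1** (Impagliazzo, Paturi, and Zane [13])**.** *For all $k$ and $\eta>0$, there is a constant $C$ with the following property. Given a $k$-CNF formula on $n$ variables, in time $O^*(2^{\eta n})$ one can list at most $2^{\eta n}$ $k$-CNF formulas on the same variables, each with at most $Cn$ clauses, such that the given formula is satisfiable if and only if some listed formula is.*

Consider a decision problem with a parameter, such as the number of vertices. We say that it *admits a tight reduction* if the following holds for all fixed $k$ and $C$. Given a $k$-CNF formula with $n$ variables and at most $Cn$ clauses, in time $2^{o(n)}$ we can list instances such that

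- each instance has size $n^{O(1)}$ and parameter at most $n+o(n)$, and
- the formula is satisfiable if and only if some listed instance is a yes-instance.

**Lemma 2.2.** *Let $c>1$. Suppose that a problem with parameter $p$ admits a tight reduction and can be solved in time $O^*(c^p)$. Then for all $k$ and $\varepsilon>0$, $k$-SAT can be solved in time $O((c+\varepsilon)^n)$.*

*Proof.* Choose $\eta>0$ with $2^\eta c<c+\varepsilon$. Apply Theorem 2.1, apply the tight reduction to each resulting formula, and solve every listed instance. The total time is $2^{\eta n+o(n)}c^{\,n+o(n)}=O((c+\varepsilon)^n)$. ∎

From now on, $k$ and $C$ are fixed, and hidden constants may depend on them. We assume that $n$ is sufficiently large, since smaller formulas can be solved directly.

### 2.2 Constraints

A *constraint* consists of a list $u_0,\dots,u_{s-1}$ of distinct variables, called its *scope*, and a set of allowed assignments to them. We always list a scope according to one fixed order of all variables. The *value* of the constraint under an assignment $x$ is
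$$g(x)=\sum_{i=0}^{s-1}2^i x_{u_i}.$$
The value determines the assignment on the scope, and hence whether the constraint is satisfied. We identify an assignment with its set of true variables.

### 2.3 Quadratic functions

A function $f:2^U\to\mathbb Z$ is *quadratic* if
$$f(S)=c_0+\sum_{u\in S}c_u+\sum_{\{u,v\}\subseteq S}c_{uv}$$
for integers $c_0,c_u,c_{uv}$. We call the numbers $c_{uv}$ its *pair coefficients*. The function is *submodular* if all pair coefficients are non-positive.

Let $\|f\|$ be the sum of the absolute values of all coefficients. Then $|f(S)|\le\|f\|$ for every $S$. An ordering of $U$ is *feasible* for $f$ if $f(S)\le0$ for each of its prefixes $S$.

## 3 Converting quadratic submodular functions to multigraphs

**Lemma 3.1.** *Let $f$ be a quadratic submodular function on $U$. In time polynomial in $|U|+\|f\|$, we can construct a multigraph $G$ with $|U|+4$ vertices and an integer $\tau$ such that $G$ has cutwidth at most $\tau$ if and only if $f$ has a feasible ordering.*

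*Proof.* Join each pair $u,v\in U$ by $-c_{uv}$ edges, and let $d_u$ be the resulting degree of $u$. Define the positive integers
$$\alpha_u=1+(d_u-2c_u)_+,\qquad \beta_u=\alpha_u+2c_u-d_u,$$
$$\gamma=1+2|c_0|,\qquad \tau=\gamma-2c_0+\sum_{u\in U}\alpha_u .$$
Add four vertices $s',s,t,t'$. For each $u\in U$, add $\alpha_u$ edges $su$ and $\beta_u$ edges $ut$. Finally, add $\gamma$ edges $st$, $\tau$ edges $s's$, and $\tau$ edges $tt'$. For every $S\subseteq U$,
$$\delta_G(\{s',s\}\cup S)=\gamma+\sum_{u\in U\setminus S}\alpha_u+\sum_{u\in S}(\beta_u+d_u)+2\sum_{\{u,v\}\subseteq S}c_{uv}=\tau+2f(S).\tag{1}$$
So a feasible ordering, preceded by $s',s$ and followed by $t,t'$, is a layout of width $\tau$.

Conversely, take a layout of width at most $\tau$. After reversing it if necessary, $s'$ precedes $s$. The cut immediately before $s$ contains the $\tau$ edges $s's$, and hence no other edge. Since $G-s'$ is connected, $s'$ is the only vertex before $s$.

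By the same argument, $t'$ is at an end of the layout and $t$ is next to it. Thus the layout starts with $s',s$ and ends with $t,t'$. By (1), the ordering of $U$ between them is feasible. ∎

## 4 Encoding satisfiability in cutwidth

Fix a $k$-CNF formula with $n$ variables and at most $Cn$ clauses. Let
$$b=\lfloor\tfrac12\log n\rfloor,\qquad R=2^b,\qquad T=6R-1,\qquad q=\lceil\sqrt{n+2}\,\rceil .$$
Divide the clauses into $N=O(n/\log n)$ sets of at most $\lfloor b/k\rfloor$ clauses each. Regard the $j$-th set as one constraint, with value $g_j\in\{0,\dots,R-1\}$. Put $\varphi_j(h)=0$ if $h$ is the value of an allowed assignment, and $\varphi_j(h)=1$ otherwise.

Our ground set $U$ has three kinds of elements.

- The *cells* form the set $P=[q]\times[q]$. We identify the variables with $n$ distinct cells, leaving at least two spare cells.
- The *clock elements* are $z_1,\dots,z_T$.
- The *readers* are $r_1,\dots,r_N$.

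Thus $|U|=n+O(n/\log n)$. For $S\subseteq U$, the *cell part* of $S$ is $S\cap P$, and its *clock part* is $S\cap\{z_1,\dots,z_T\}$. Let $Z_t=\{z_1,\dots,z_t\}$ for $0\le t\le T$. In formulas defining a function of $S$, the symbols $z_t$ and $r_j$ denote the indicators of $z_t\in S$ and $r_j\in S$.

### 4.1 Expressing a constraint by thresholds

**Lemma 4.1.** *Let $\varphi:\{0,\dots,R-1\}\to\{0,1\}$, and let*
$$p(h)=2h^2+(\varphi(1)-\varphi(0)-1)h+\varphi(0).$$
*We can construct a non-increasing sequence $\theta(0),\dots,\theta(T)$ whose set of terms is $\{0,\dots,R-1\}$ and which satisfies*
$$\sum_{t=0}^T(h-\theta(t))_+=p(h)-\varphi(h)\qquad\text{for all }h\in\{0,\dots,R-1\}.$$

*Proof.* We specify the number $m_i$ of occurrences of each $i$. Let $m_0=1$. For $0<i<R-1$, let
$$m_i=4-\bigl(\varphi(i-1)-2\varphi(i)+\varphi(i+1)\bigr)\in\{2,\dots,6\}.$$
Let $m_{R-1}=6R-\sum_{i<R-1}m_i$, which is positive. The sequence then has $6R=T+1$ terms.

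Both sides of the claimed identity equal $0$ at $h=0$ and $1$ at $h=1$. Both have second difference $m_i$ at each $i$ with $0<i<R-1$. Hence they agree on $\{0,\dots,R-1\}$. ∎

### 4.2 Checking an assignment

Let $p_j$ and $\theta_j$ be obtained by applying Lemma 4.1 to $\varphi_j$. For $X\subseteq P$, define
$$V_t(X)=\sum_{j=1}^N\bigl(g_j(X)-\theta_j(t)\bigr)_+\in\{0,\dots,NR\}.$$
Fix integers $v_0,\dots,v_T\in\{0,\dots,NR\}$. They are guesses for the numbers $V_t(X)$ of a satisfying assignment. Define
$$Q(X)=\sum_{j=1}^N p_j(g_j(X))-\sum_{t=0}^T v_t .$$
By Lemma 4.1,
$$Q(X)+\sum_{t=0}^T\bigl(v_t-V_t(X)\bigr)=\sum_{j=1}^N\varphi_j(g_j(X)),\tag{2}$$
and the right side is the number of constraints violated by $X$.

For $S\subseteq U$ with cell part $X$, let
$$\bar v(S)=v_0+\sum_{t=1}^T(v_t-v_{t-1})z_t,\qquad \bar\theta_j(S)=\theta_j(0)+\sum_{t=1}^T\bigl(\theta_j(t)-\theta_j(t-1)\bigr)z_t,$$
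$$F(S)=Q(X)+(T+1)\Bigl(\bar v(S)-\sum_{j=1}^N r_j\bigl(g_j(X)-\bar\theta_j(S)\bigr)\Bigr).$$
The function $F$ is quadratic. Each $g_j$ has non-negative coefficients and each $\theta_j$ is non-increasing. Therefore a pair coefficient of $F$ can be positive only for a pair of cells.

**Lemma 4.2.** *Let $X\subseteq P$.*

1. *Suppose that for every $t\in\{0,\dots,T\}$, some set $S$ with cell part $X$ and clock part $Z_t$ has $F(S)\le0$. Then $X$ satisfies the formula.*
2. *Suppose that $X$ satisfies the formula and $v_t=V_t(X)$ for all $t$. Then $U\setminus P$ has an ordering in which $z_1,\dots,z_T$ appear in this order and $F(X\cup Y)=0$ for every prefix $Y$.*

*Proof.* If $S$ has cell part $X$ and clock part $Z_t$, then $\bar v(S)=v_t$ and $\bar\theta_j(S)=\theta_j(t)$. So
$$F(S)\ge Q(X)+(T+1)\bigl(v_t-V_t(X)\bigr).\tag{3}$$
Equality holds if $S$ contains every $r_j$ with $g_j(X)>\theta_j(t)$ and no $r_j$ with $g_j(X)<\theta_j(t)$.

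For the first statement, sum (3) over all $t$ and divide by $T+1$. By (2), the number of violated constraints is at most $0$.

For the second statement, (2) gives $Q(X)=0$, so the right side of (3) is $0$ for every $t$. By Lemma 4.1, for each $j$ there is $t_j$ with $\theta_j(t_j)=g_j(X)$. Place $r_j$ so that exactly $t_j$ clock elements precede it.

Consider a prefix with clock part $Z_t$. If it contains $r_j$, then $t\ge t_j$, and so $\theta_j(t)\le g_j(X)$. Otherwise $t\le t_j$, and so $\theta_j(t)\ge g_j(X)$. Thus equality holds in (3). ∎

### 4.3 Holding an assignment fixed

To use Lemma 4.2, we must force all clock elements to appear between two consecutive cells.

A *line* is a row or a column of $P$. Each cell lies on two lines, and two distinct cells share at most one line. Fix an integer $a_\ell\in\{0,\dots,q\}$ for every line $\ell$. We require that the sum of these integers over the rows and their sum over the columns equal the same number $a$, and that $0<a<q^2$.

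For $S\subseteq U$, write $d_\ell=|S\cap\ell|-a_\ell$ and $d=|S\cap P|-a$. Let
$$\Pi=\sum_{t=1}^{T-1}z_{t+1}(1-z_t).$$
Then $\Pi\ge0$, with equality exactly when the clock part of $S$ is one of $Z_0,\dots,Z_T$. Define the quadratic function
$$H(S)=3\sum_\ell d_\ell^2-4d^2-3d\,(z_1+z_T-1)+2\Pi .$$

**Lemma 4.3.** *The function $H$ has the following properties.*

1. *All its pair coefficients are non-positive. Those of pairs of cells are at most $-2$.*
2. *For every ordering feasible for $H$, there is $X\subseteq P$ with the following property. For each $t\in\{0,\dots,T\}$, some prefix $S$ has cell part $X$, clock part $Z_t$, and $H(S)=0$.*
3. *Let $X\subseteq P$ satisfy $|X\cap\ell|=a_\ell$ for all lines $\ell$. If $S$ has cell part $X$ and clock part $Z_t$, then $H(S)=0$. If $S\subsetneq X$ or $S\supsetneq X\cup(U\setminus P)$, then $H(S)\le-1$.*

*Proof.* The coefficient of two cells is $6-8$ if they share a line and $-8$ otherwise. The other non-zero pair coefficients are $-3$ and $-2$. This proves the first statement.

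For the second statement, let $u$ and $u'$ be the $a$-th and $(a+1)$-th cells of the ordering. Let $X$ be the set of the first $a$ cells.

If $d=\pm1$, then $d_\ell\ne0$ for some row and for some column. In that case $3\sum_\ell d_\ell^2-4d^2\ge2$. The prefix ending just before $u$ has $d=-1$, so it satisfies
$$0\ge H\ge 2+3(z_1+z_T-1)+2\Pi .$$
This forces $z_1=z_T=0$ and $\Pi=0$. Hence no clock element precedes $u$.

The prefix ending with $u'$ has $d=1$, so it satisfies
$$0\ge H\ge 2-3(z_1+z_T-1)+2\Pi .$$
This forces $z_1=z_T=1$ and $\Pi=0$. Hence every clock element precedes $u'$.

It follows that for every $t$, some prefix has cell part $X$ and exactly $t$ clock elements. For this prefix, $d=0$ and $0\ge H=3\sum_\ell d_\ell^2+2\Pi$. So $H=\Pi=0$, and its clock part is $Z_t$.

The first claim of the third statement is immediate from the definition. For the other claim, let $Y$ be the symmetric difference of $S\cap P$ and $X$, and let $y=|Y|\ge1$. In both cases,
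$$|d_\ell|=|Y\cap\ell|,\qquad |d|=y,\qquad d\,(z_1+z_T-1)=y.$$
Counting ordered pairs of cells on a common line gives $\sum_\ell|Y\cap\ell|^2\le2y+y(y-1)$. Since $\Pi=0$,
$$H(S)\le3(y^2+y)-4y^2-3y=-y^2\le-1.\qquad∎$$

### 4.4 Combining the two functions

**Proposition 4.4.** *In time $2^{O(\sqrt n\log n)}$, we can list quadratic submodular functions $f$ on $U$, each with $\|f\|=n^{O(1)}$, such that the formula is satisfiable if and only if some listed function has a feasible ordering.*

*Proof.* For every choice of the integers $v_t$ and $a_\ell$ as above, we list
$$f=\Lambda H+F,\qquad\text{where }\Lambda=\|F\|+1.$$
There are at most $(NR+1)^{6R}(q+1)^{2q}=2^{O(\sqrt n\log n)}$ choices, and $\|f\|=n^{O(1)}$.

The positive pair coefficients of $F$ belong to pairs of cells and are less than $\Lambda$. By Lemma 4.3(1), $f$ is submodular. Since $|F(S)|<\Lambda$, the numbers $f(S)$ and $H(S)$ have the same sign whenever $H(S)\neq0$.

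Suppose that some $f$ has a feasible ordering. This ordering is also feasible for $H$. The prefixes given by Lemma 4.3(2) satisfy $F(S)=f(S)\le0$. By Lemma 4.2(1), the formula is satisfiable.

Conversely, let $X$ be a satisfying assignment. Using the spare cells, we may assume that $\emptyset\ne X\ne P$. Choose $a_\ell=|X\cap\ell|$ and $v_t=V_t(X)$. Order $U$ by listing $X$, then $U\setminus P$ as in Lemma 4.2(2), and then $P\setminus X$.

A prefix with cell part $X$ has $H=F=0$. Every other prefix has $H\le-1$ by Lemma 4.3(3). Thus the ordering is feasible for $f$. ∎

*Proof of Theorem 1.1.* By Proposition 4.4 and Lemma 3.1, deciding whether a multigraph has cutwidth at most $\tau$ admits a tight reduction, with the number of vertices as the parameter. Apply Lemma 2.2. ∎

## 5 Vertex covers and join ordering

*Proof of Corollary 1.3.* Let $G$ be a multigraph constructed for Theorem 1.1, and obtain $G'$ by subdividing every edge once. Then $G'$ is simple and bipartite, and $V(G)$ is a vertex cover of $G'$.

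The two graphs have the same cutwidth. Indeed, given a layout of $G$, we can insert each new vertex between the ends of its edge without increasing the width. Conversely, $\delta_G(S\cap V(G))\le\delta_{G'}(S)$ for all $S\subseteq V(G')$, so deleting the new vertices from a layout of $G'$ does not increase the width. The corollary follows from Lemma 2.2. ∎

*Proof of Corollary 1.4.* Let $f$ be a function listed in Proposition 4.4, with coefficients $c_0,c_u,c_{uv}$. If $c_0>0$, then $f$ has no feasible ordering and we discard it. Otherwise put $K=\|f\|$, $W=2K+1$, and $B=|U|+1$. The relations are the elements of $U$ and one new relation $\rho$, with
$$N_\rho=B^{K+c_0},\qquad N_u=B^{W+c_u},\qquad \sigma_{\rho u}=B^{-W},\qquad \sigma_{uv}=B^{c_{uv}} .$$
These numbers have $n^{O(1)}$ bits. For $S\subseteq U$, the size of $S\cup\{\rho\}$ is $B^{K+f(S)}$. If $S$ is non-empty, then the size of $S$ is $B^{W|S|+f(S)-c_0}\ge B^{K+1}$.

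A plan has $B-1$ internal nodes, and all sizes are integer powers of $B$. So, under either cost function, a plan costs less than $B^{K+1}$ exactly when every internal node has size at most $B^K$.

In such a plan, every internal node is an ancestor of $\rho$. The plan is therefore left-deep. Its internal nodes correspond to the sets $S\cup\{\rho\}$, where $S$ runs over the non-empty prefixes of an ordering of $U$, and this ordering is feasible for $f$. Conversely, every feasible ordering gives such a plan. Thus all four versions of the problem admit tight reductions, and Lemma 2.2 applies. ∎

## 6 Encoding satisfiability in linear arrangement

The notation in this section is independent of Sections 3–5. We view a layout of a set $U$ with $M+1$ elements as a bijection $\pi:U\to\{0,\dots,M\}$. A *length function* is a function
$$\Phi(\pi)=c+\sum_{\{u,v\}\subseteq U}w_{uv}\,|\pi(u)-\pi(v)|$$
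whose coefficients lie in $\frac14\mathbb Z$ and may be negative. A function is *expressible* on a set of layouts if it agrees there with a length function. Integer combinations of expressible functions are expressible. Every length function constructed below is computable in polynomial time and has coefficients of absolute value $n^{O(1)}$.

### 6.1 Converting length functions to multigraphs

**Lemma 6.1.** *Let $\Phi_1,\dots,\Phi_4$ be length functions on $U$. Suppose that each $\Phi_i$ is non-negative on all layouts at which $\Phi_1,\dots,\Phi_{i-1}$ vanish. Then we can construct a multigraph $G$ on $U$ and an integer $\tau$ such that $G$ has a layout of length at most $\tau$ if and only if $\Phi_1,\dots,\Phi_4$ have a common zero. The time is polynomial in $|U|$ and the absolute values of the coefficients.*

*Proof.* After multiplying by $4$, all coefficients are integers. Choose a polynomially bounded integer $B\ge2$ with $|\Phi_i(\pi)|\le B-1$ for all $i$ and $\pi$. Let $\Phi=\sum_{i=1}^4B^{4-i}\Phi_i$.

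At a common zero, $\Phi=0$. At any other layout, the first non-zero $\Phi_i$ is at least $1$, and the later terms of $\Phi$ have total absolute value at most $B^{4-i}-1$. So $\Phi>0$ there.

Let $c$ and $w_{uv}$ be the coefficients of $\Phi$, and let $\mu=\max|w_{uv}|$. Join $u$ and $v$ by $\mu+w_{uv}$ edges. The sum of all pairwise distances in any layout is $\binom{M+2}{3}$. Hence $\pi$ has length $\Phi(\pi)+\tau$, where $\tau=\mu\binom{M+2}3-c$. ∎

### 6.2 Assigning positions

Fix a $k$-CNF formula with $n$ variables and at most $Cn$ clauses. Let
$$\lambda=\lfloor(\log n)^{1/5}\rfloor,\qquad b=k\lambda^4,\qquad R=2^b=n^{o(1)}.$$
After adding fewer than $\lambda$ unused variables, divide the variables into *groups* of size $\lambda$. Divide the clauses into $N=O(n/\lambda^3)$ sets of at most $\lambda^3$ clauses each.

Regard the $j$-th set of clauses as a constraint whose scope is the union of all groups that these clauses meet. The scope has at most $b$ variables, so its value $g_j$ lies in $\{0,\dots,R-1\}$. Let $p$ be a prime with $n/\lambda\le p\le3n/\lambda$, and put $L=p+R+N$. Note that $N<p$.

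We need to shift the values of the constraints so that they become distinct. We use the collision count for linear hashing, as in [10].

**Lemma 6.2.** *In time $2^{o(n)}$, we can list vectors $(s_1,\dots,s_N)\in\{0,\dots,L\}^N$ with the following property. For every assignment $x$, there is a listed vector for which the numbers $s_j+g_j(x)$ are distinct elements of $\{0,\dots,L-1\}$.*

*Proof.* Choose $\alpha\in\{0,\dots,p-1\}$, a set $J\subseteq[N]$ with $|J|\le N^2/p$, and a number $h_j\in\{0,\dots,R-1\}$ for each $j\in J$. For every such choice, list the vector
$$s_j=\begin{cases}\alpha j\bmod p&\text{if }j\notin J,\\ p+R+j-1-h_j&\text{if }j\in J.\end{cases}$$
Since $N^2/p=O(n/\lambda^5)$, the number of choices is at most $p\,2^NR^{N^2/p}=2^{O(n/\lambda)}$.

Fix $x$. For distinct $i,j\in[N]$, exactly one $\alpha$ satisfies
$$\alpha i+g_i(x)\equiv\alpha j+g_j(x)\pmod p.$$
So for some $\alpha$, this congruence holds for at most $N^2/(2p)$ unordered pairs. Let $J$ be the union of these pairs, and let $h_j=g_j(x)$ for $j\in J$. For $j\notin J$, the numbers $s_j+g_j(x)$ are distinct and less than $p+R$. For $j\in J$, we have $s_j+g_j(x)=p+R+j-1$. ∎

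A *guess* consists of

- a vector $(s_1,\dots,s_N)$ listed in Lemma 6.2,
- a set $\Sigma\subseteq\{0,\dots,L-1\}$ of size $N$, and
- a number $a_i\in\{0,\dots,\lambda\}$ for each group $i$.

There are $2^{o(n)}$ guesses. Fix one of them. We create positions $0,\dots,M$ from left to right as follows.

1. For each group $i$, create two *marked* positions followed by $a_i$ positions. The latter form the *left bay* of group $i$.
2. For each $h=0,\dots,L-1$, create two marked positions followed by one position $o_h$. If $h\in\Sigma$, then $o_h$ forms a bay by itself, called a *slot*. Otherwise $o_h$ is marked.
3. For each group $i$, create two marked positions followed by $\lambda-a_i$ positions. The latter form the *right bay* of group $i$.
4. Create one last marked position.

Left and right bays may be empty. Note that $o_h=o_0+3h$.

The set $U$ consists of the variables, which we again call *cells*, the *readers* $r_1,\dots,r_N$, and a *marker* $z_y$ for every marked position $y$. Then $|U|=M+1=n+O(n/\lambda)$.

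A layout is *proper* if

- every marker $z_y$ is at position $y$,
- every reader is in a slot, and
- every cell is in one of the two bays of its group.

A proper layout defines an assignment $x$, where $x_u=1$ exactly when $u$ is in a left bay. This assignment has $a_i$ true variables in group $i$.

**Lemma 6.3.** *The following hold.*

1. *Let $u$ be a cell or a reader. Let $\eta$ be a function on the unmarked positions that is affine with integer coefficients on each bay. Then $\eta(\pi(u))$ is expressible on the layouts in which every marker $z_y$ is at position $y$.*
2. *There are length functions $\Phi_1,\Phi_2,\Phi_3$ that satisfy the non-negativity condition of Lemma 6.1 and whose common zeros are exactly the proper layouts and their reversals.*

*Proof.* For each non-empty bay, extend $\eta$ by its affine formula to the two adjacent marked positions. There is no conflict, because any two bays are separated by at least two marked positions. Put $\eta=0$ at the remaining marked positions.

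Let $e_y$ be the second difference of $\eta$ at $y$. It vanishes at every unmarked position. The function $h\mapsto|h-y|$ has second difference $2$ at $y$ and $0$ elsewhere. So there are integers $c,c'$ with
$$2\eta(h)=c+c'h+\sum_{\substack{0<y<M\\ y\text{ marked}}}e_y\,|h-y|\qquad(0\le h\le M).$$
For $h=\pi(u)$, we have $h=|\pi(u)-\pi(z_0)|$ and $|h-y|=|\pi(u)-\pi(z_y)|$. This proves the first statement.

For the second statement, let $\Phi_1=M-|\pi(z_0)-\pi(z_M)|$. It is non-negative and vanishes exactly when $z_0$ and $z_M$ are the ends of the layout. Length functions are invariant under reversal, so we may then assume that $\pi(z_0)=0$. On these layouts, $\pi(u)=|\pi(u)-\pi(z_0)|$ is expressible. So is $\pi(u)^2$, because
$$\sum_{v\in U}|\pi(u)-\pi(v)|=\pi(u)^2-M\pi(u)+\tbinom{M+1}2 .$$
Let $\Phi_2$ express $\sum_y(\pi(z_y)-y)^2$, where the sum is over all marked positions.

Finally, let $\Phi_3$ express the number of cells outside the bays of their groups plus the number of readers outside the slots. The contribution of each vertex is constant on each bay, so the first statement applies. ∎

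### 6.3 Checking a constraint

Put
$$W=4M^2,\qquad K=8b^2\lambda W,\qquad \ell_j(x)=o_0+3\bigl(s_j+g_j(x)\bigr).$$
We want the reader $r_j$ to be at position $\ell_j(x)$.

**Lemma 6.4.** *For every $j\in[N]$, there is an integer-valued function $E_j$ on proper layouts such that*
$$K\bigl(\pi(r_j)-\ell_j(x)\bigr)^2+E_j(\pi)$$
*is expressible on proper layouts. Moreover, $|E_j|\le W/4$, and $E_j$ depends only on the positions of the cells in the $j$-th scope.*

*Proof.* Write $r=r_j$. The square is an integer combination of $1$, $\pi(r)$, $\pi(r)^2$, and the functions $x_u$, $x_u\pi(r)$, $x_ux_v$, where $u$ and $v$ are distinct cells in the scope. The coefficients of the products $x_ux_v$ are non-negative and have sum at most $9R^2$.

By Lemma 6.3(1), the functions $\pi(r)$, $\pi(r)^2$, $x_u$, and $(2x_u-1)\pi(u)$ are expressible on proper layouts. Its proof shows that their coefficients lie in $\frac12\mathbb Z$. Since $r$ lies between the left bays and the right bays,
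$$x_u\pi(r)=\tfrac12\Bigl(|\pi(r)-\pi(u)|+\pi(r)+(2x_u-1)\pi(u)\Bigr).$$
So $x_u\pi(r)$ is expressible as well.

It remains to approximate $Kx_ux_v$. Let $\alpha_u$ and $\beta_u$ be the marked positions created immediately before the left and the right bay of the group of $u$. The *reference point* of $u$ is $\alpha_u$ if $x_u=1$ and $\beta_u$ otherwise. The *offset* of $u$ is $\pi(u)$ minus its reference point, and it lies in $[\lambda]$.

The distance $D$ between the reference points of $u$ and $v$ is a function of $(x_u,x_v)\in\{0,1\}^2$. We can therefore write $D=A(x_u,x_v)-\kappa x_ux_v$, where $A$ is affine with integer coefficients and
$$\begin{aligned}\kappa&=(\beta_v-\alpha_u)+(\beta_u-\alpha_v)-|\alpha_u-\alpha_v|-|\beta_u-\beta_v|\\&=2\bigl(\min(\beta_u,\beta_v)-\max(\alpha_u,\alpha_v)\bigr).\end{aligned}$$
By construction, $2L\le\kappa\le2M$.

The distance $|\pi(u)-\pi(v)|$ differs from $D$ by at most $\lambda$. Hence the expressible function
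$$\lfloor K/\kappa\rfloor\,\bigl(A(x_u,x_v)-|\pi(u)-\pi(v)|\bigr)$$
differs from $Kx_ux_v$ by at most
$$\kappa+\frac{\lambda K}{\kappa}\le2M+\frac{\lambda K}{2L}\le\frac{\lambda K}{L}.$$
The last inequality uses $K\ge4M^2\ge4ML$. The difference is an integer that depends only on $\pi(u)$ and $\pi(v)$.

Substitute these approximations, and let $E_j$ be the total error. Then
$$|E_j|\le\frac{9R^2\lambda K}{L}=\frac{72R^2b^2\lambda^2}{L}\,W\le\frac W4,$$
because $R^2b^2\lambda^2=n^{o(1)}$ and $L\ge n/\lambda$. ∎

We now remove the error. A proper layout is *sorted* if the cells in every bay appear in the fixed order of the variables.

**Lemma 6.5.** *For every $j\in[N]$, there is a length function $\Psi_j$ such that the following hold for every proper layout $\pi$ with assignment $x$.*

1. *We have $\Psi_j(\pi)\ge0$.*
2. *If $\Psi_j(\pi)=0$, then $x$ satisfies the $j$-th constraint.*
3. *If $x$ satisfies the $j$-th constraint, $\pi$ is sorted, and $\pi(r_j)=\ell_j(x)$, then $\Psi_j(\pi)=0$.*

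*Proof.* Let $u_0,u_1,\dots$ be the cells in the scope, and define
$$\Gamma(\pi)=E_j(\pi)-W\sum_i i\cdot\operatorname{offset}(u_i).$$
This function depends only on the positions of these cells, and
$$|\Gamma|\le W/4+b^2\lambda W\le K/4.$$

Call an assignment $\xi$ to the scope *consistent* if it has $a_i$ true variables in each group $i$ of the scope. The scope is a union of groups. So a consistent $\xi$ determines a unique sorted placement of these cells in their bays. Let $\gamma(\xi)$ be the value of $\Gamma$ at that placement.

By the rearrangement inequality, any other placement with assignment $\xi$ makes $\sum_i i\cdot\operatorname{offset}(u_i)$ smaller by at least $1$. It changes $E_j$ by at most $W/2$. Therefore $\gamma(\xi)$ is the minimum of $\Gamma$ over all placements with assignment $\xi$.

For a slot $y$, define
$$\eta(y)=\begin{cases}\gamma(\xi)&\text{if }y=\ell_j(\xi)\text{ for a consistent }\xi\text{ satisfying the constraint},\\ -K/2&\text{otherwise.}\end{cases}$$
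This is well defined because $\ell_j$ is injective on assignments to the scope. It can be computed by examining at most $R$ assignments.

By Lemmas 6.3(1) and 6.4, there is a length function $\Psi_j$ that on proper layouts equals
$$K\bigl(\pi(r_j)-\ell_j(x)\bigr)^2+\Gamma(\pi)-\eta(\pi(r_j)).$$
There are three cases.

- If $\pi(r_j)\ne\ell_j(x)$, then $\Psi_j\ge K-K/4-K/4>0$.
- If $\pi(r_j)=\ell_j(x)$ and $x$ violates the constraint, then $\Psi_j\ge-K/4+K/2>0$.
- Otherwise $\Psi_j=\Gamma(\pi)-\gamma(\xi)$, where $\xi$ is the restriction of $x$ to the scope. This is non-negative, and it is zero if $\pi$ is sorted. ∎

### 6.4 Completing the reduction

*Proof of Theorem 1.2.* For every guess, take $\Phi_1,\Phi_2,\Phi_3$ from Lemma 6.3(2), and let $\Phi_4=\sum_{j=1}^N\Psi_j$. By Lemma 6.5(1) and invariance under reversal, Lemma 6.1 applies to these four functions. In total we obtain $2^{o(n)}$ pairs $(G,\tau)$. Each $G$ has $n+o(n)$ vertices and $n^{O(1)}$ edges.

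Suppose that some $G$ has a layout of length at most $\tau$. Then $\Phi_1,\dots,\Phi_4$ have a common zero. After reversal if necessary, it is a proper layout at which every $\Psi_j$ vanishes. By Lemma 6.5(2), its assignment satisfies the formula.

Conversely, let $x$ be a satisfying assignment. Choose $(s_1,\dots,s_N)$ for $x$ by Lemma 6.2. Let $\Sigma=\{s_j+g_j(x):j\in[N]\}$, and let $a_i$ be the number of true variables in group $i$. For this guess, the positions $\ell_1(x),\dots,\ell_N(x)$ are distinct and are exactly the slots.

Hence there is a sorted proper layout with assignment $x$ in which every $r_j$ is at position $\ell_j(x)$. By Lemma 6.5(3), it is a common zero of $\Phi_1,\dots,\Phi_4$, so the corresponding $G$ has a layout of length at most $\tau$.

Thus deciding whether a multigraph has a layout of length at most $\tau$ admits a tight reduction. The theorem follows from Lemma 2.2. ∎
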